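\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[text={6.25in,9in},centering]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pcal}{\mathcal{P}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Dynamical Basis Methods for Volume-Preserving Integration\\ without Quadrature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study one-step methods for ordinary differential equations with a divergence-free vector field in dimension $d\geq3$. The volume-preserving methods known for general fields of this kind require exact antiderivatives, while several large classes of methods that only evaluate the field are known not to preserve volume. We construct volume-preserving methods of arbitrary order that use only the values of the field, and of finitely many of its derivatives, at a fixed number of points near the current state. The methods share with dynamical reduced basis methods the idea of a moving symplectic subspace: the field is split along planes, one of which rotates with a coordinate. The rotation replaces the integration needed in classical splittings by a finite recursion. Each stage amounts to one scalar equation, and the derivatives involved have order at most $\min\{d-2,\,5+\lceil\log_2\log_2d\rceil\}$. We also prove that no local splitting along fixed subspaces exists, and that no derivative-free method and no explicit method preserves volume. In three dimensions, access to the Jacobian is therefore both necessary and sufficient.
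\end{abstract}

\textbf{MSC 2020.} 65P10, 65L05, 37M15.

\textbf{Keywords.} Volume-preserving integrators, divergence-free vector fields, splitting methods, dynamical bases, geometric numerical integration.

\section{Introduction}

Divergence-free vector fields govern particle paths in incompressible fluids, magnetic field lines, and many of the systems used in molecular dynamics and sampling. Their flows preserve volume. A discretization that does not can create attractors and repellers which the differential equation does not have.

The problem we address is the following. Consider
\begin{equation}\label{eq:ode}
\dot x=f(x),\qquad \dv f=0,
\end{equation}
with $f$ smooth on an open subset of $\R^d$. Is there a consistent one-step method $\Phi_h$ with $\det D\Phi_h=1$ for every such $f$ which, like a Runge--Kutta or a Taylor method, accesses $f$ only through its values and derivatives at a fixed number of points near the current state?

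For $d=2$ any symplectic Runge--Kutta method will do. For $d\geq3$ the known results on methods of this kind are negative. Feng and Shang \cite{FS95} showed that a consistent method acting on linear systems through an analytic stability function preserves volume only if that function is the exponential. Chartier and Murua \cite{CM07} and Iserles, Quispel and Tse \cite{IQT07} ruled out B-series methods. Aromatic series \cite{MKV16} provide a wider class to search in, but Laurent, McLachlan, Munthe-Kaas and Verdier \cite{LMMV23} proved that aromatic Runge--Kutta methods fail as well. We refer to \cite{IQ18,LMMV23} for accounts of the problem.

The positive results use more information on $f$. The splitting of \cite{FS95} and the correction method of Quispel \cite{Q95} apply to all divergence-free fields, but they require exact integrals of derivatives of $f$ along coordinate lines, see \cite[Section VI.9]{HLW06}. Such integrals are available for polynomial and trigonometric polynomial fields, for which efficient methods exist \cite{QM03,MMQZ08,XZ13}. Certain Runge--Kutta methods preserve volume for special classes of fields \cite{BMQW16}. For a general field one can approximate the stream functions of the splitting by a quadrature rule. This keeps the volume but changes the differential equation, so the number of nodes has to grow as $h\to0$, and $f$ has to be sampled far from the trajectory. To our knowledge, the question above has remained open in every dimension $d\geq3$.

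In this work we answer it affirmatively, in every dimension and for every order of accuracy. Our construction shares the idea of a moving subspace with the dynamical reduced basis method of Pagliantini \cite{P21}, which builds on dynamical low-rank approximation \cite{KL07}. There, a fixed symplectic subspace is replaced by one spanned by a moving orthosymplectic basis $U$. A symplectic integrator is used within the subspace, and the part of the vector field normal to it is accounted for by the velocity of the basis, which satisfies $U^\top\dot U=0$. A moving plane plays a similar role in our splitting of \eqref{eq:ode}, with two differences. The basis moves with a coordinate of the phase space instead of time. Moreover, its velocity is prescribed, and the coefficient multiplying it is the unknown. This coefficient can be read off from the normal component of $f$ without integration. The resulting field of planes is not integrable, but a symplectic Euler step along it still preserves volume exactly.

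Two other ingredients have known antecedents. Solving an underdetermined linear differential equation by differentiation alone is the mechanism behind Gromov's algebraic solvability \cite[Section 2.3.8]{G86} and flatness in control theory \cite{FLMR95}. In three dimensions, our decomposition is the reduction of a $2$-form along a contact structure that underlies Rumin's complex \cite{R94}. Also, the elementary step we use is a relative of the maps defined by generating forms in \cite{Q95,VXZ16}. We are not aware of an earlier combination of these ideas in numerical integration.

We complement the construction with three impossibility results, which show that the motion of the plane, the use of derivatives, and implicitness are all needed. They assume no equivariance. Our methods are themselves not affine equivariant, so they do not answer the narrower question, studied in \cite{MKV16,LMMV23}, of whether a volume-preserving method with an aromatic series exists.

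The paper proceeds as follows. Section~\ref{sec:schemes} defines the class of methods. Section~\ref{sec:step} introduces the elementary step on a moving plane, and Section~\ref{sec:split} derives the splitting. The integrators are assembled in Section~\ref{sec:method} and written out for $d=3$ in Section~\ref{sec:example}. Section~\ref{sec:lower} contains the impossibility results, and Section~\ref{sec:concl} lists some open questions.

\section{Volume-preserving one-step schemes}\label{sec:schemes}

All functions and fields are smooth, and $e_1,e_2,\ldots$ are the canonical basis vectors. For vector fields $X,Y$, a function $\psi$ and a skew-symmetric matrix field $A$ we write
\[
X\psi:=X\cdot\nabla\psi,\qquad X\wedge Y:=XY^\top-YX^\top,\qquad (\Dv A)_i:=\sum_{l}\partial_lA_{il}.
\]
Note that $\dv\Dv A=0$. Let $\Pcal_k$ be the space of polynomial vector fields on $\R^d$ of degree at most $k$, and let $\Pcal_k^0$ be its divergence-free subspace. We denote by $j^kf(c)\in\Pcal_k$ the Taylor polynomial of degree $k$ of $z\mapsto f(c+z)$.

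\begin{definition}\label{def:scheme}
An $s$-stage \emph{scheme of depth $k$} is a one-step method of the form
\begin{equation}\label{eq:scheme}
c_i=x+h\,G_i(h,x,c,K),\quad K_i=j^kf(c_i),\quad 1\leq i\leq s,\qquad \Phi_h(x)=x+h\,H(h,x,c,K),
\end{equation}
where $c=(c_1,\ldots,c_s)$, $K=(K_1,\ldots,K_s)$, and $G_i$, $H$ are smooth functions that do not depend on $f$. The scheme is \emph{consistent} if
\[
H\big(0,x,(x,\ldots,x),(P,\ldots,P)\big)=P(0)\qquad\forall\,x\in\R^d,\ P\in\Pcal^0_k.
\]
It is \emph{explicit} if each $G_i$ involves only $h$, $x$ and the pairs $(c_j,K_j)$ with $j<i$.
\end{definition}

Runge--Kutta and partitioned Runge--Kutta methods have depth $0$, Rosenbrock methods have depth $1$, and Taylor methods are explicit schemes of finite depth. For small $h$ the stage equations are a contraction near $(x,\ldots,x)$, and we always take the corresponding solution. Here and below, ``small $h$'' means $|h|\leq h_0$, where $h_0$ depends only on the scheme and on bounds for $|x|$ and for the $C^{k+1}$ norm of $f$ near $x$. A scheme is \emph{volume preserving} if $\det D\Phi_h(x)=1$ for all divergence-free $f$ and all small $h$.

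The following facts will be used in Section~\ref{sec:lower}.

\begin{lemma}\label{lem:poly}
Let $d\geq2$.
\begin{itemize}
\item[(i)] The divergence-free homogeneous polynomial fields of degree $m$ are spanned by the fields $a(\xi\cdot z)^m$ with $\xi\neq0$ and $a\cdot\xi=0$.
\item[(ii)] Given $P\in\Pcal_m^0$, $c\in\R^d$ and $\rho>0$, there is a divergence-free field that is supported in the ball of radius $\rho$ around $c$ and equals $P(\cdot-c)$ near $c$. It depends linearly on $P$, and on $c$ by translation.
\end{itemize}
\end{lemma}
\begin{proof}
If $P$ is divergence free and homogeneous of degree $m$, Euler's identity gives $P=\Dv A$ with $A=(P\wedge z)/(m+d-1)$. The matrix $A$ is a sum of terms $S(\xi\cdot z)^{m+1}$ with $S$ constant and skew-symmetric, and $\Dv\big(S(\xi\cdot z)^{m+1}\big)=(m+1)(\xi\cdot z)^mS\xi$ with $S\xi\cdot\xi=0$. This proves (i). For (ii), multiply the potential $A$ of each homogeneous part by a cut-off function.
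\end{proof}

\section{Symplectic Euler step on a moving plane}\label{sec:step}

Let $Z$ be a divergence-free field with complete flow $\varphi^t$, and let
\begin{equation}\label{eq:g}
g=p\,Z+q\,e_l,\qquad\mbox{so that}\qquad \dv g=Zp+\partial_lq,
\end{equation}
for some functions $p$ and $q$. We define the \emph{elementary step} $\Psi_h:x\mapsto y$ for $g$ through an intermediate point $c$:
\begin{equation}\label{eq:step}
x=c-h\,q(c)\,e_l,\qquad y=\varphi^{hp(c)}(c).
\end{equation}
If $Z=e_i$ with $i\neq l$, this is the symplectic Euler method in the $(x_i,x_l)$-plane. In general the planes spanned by $Z$ and $e_l$ vary from point to point, and they need not be tangent to any family of surfaces. This does not affect the Jacobian determinant.

\begin{proposition}\label{prop:step}
For small $h$, the step $\Psi_h$ and its adjoint $\Psi_h^*:=\Psi_{-h}^{-1}$ are each determined by one scalar equation. Both are equal to $x+hg(x)+O(h^2)$, and, with $c$ the respective intermediate point,
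\begin{equation}\label{eq:det}
\det D\Psi_h(x)=1+\frac{h\dv g(c)}{1-h\,\partial_lq(c)},\qquad
\det D\Psi^*_h(x)=1+\frac{h\dv g(c)}{1-h\,Zp(c)}.
\end{equation}
\end{proposition}
\begin{proof}
The first relation in \eqref{eq:step} says that $c=x+te_l$ with $t=hq(x+te_l)$, which is a scalar contraction for small $h$. Hence $y=x+h(qe_l+pZ)(x)+O(h^2)$. Since $Z(\varphi^t(c))=D\varphi^t(c)Z(c)$, we have
\[
\frac{\partial x}{\partial c}=I-h\,e_l\nabla q(c)^\top,\qquad
\frac{\partial y}{\partial c}=D\varphi^t(c)\big|_{t=hp(c)}\big(I+h\,Z(c)\nabla p(c)^\top\big).
\]
By Liouville's theorem $\det D\varphi^t=1$, and the remaining factors are rank-one perturbations of the identity. Therefore
\[
\det D\Psi_h(x)=\frac{1+h\,Zp(c)}{1-h\,\partial_lq(c)},
\]
and \eqref{eq:g} gives the first formula in \eqref{eq:det}. The adjoint is given by $c=\varphi^t(x)$ with $t=hp(\varphi^t(x))$, followed by $y=c+hq(c)e_l$. Its determinant is $(1+h\partial_lq(c))/(1-hZp(c))$.
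\end{proof}

\section{Splitting with a dynamical basis}\label{sec:split}

We say that a scalar or matrix expression in $f$ has \emph{depth} $m$ if it is a linear combination of the derivatives $\partial^\alpha f_i(x)$, $|\alpha|\leq m$, with smooth coefficients that depend on $x$ only. Depth $-1$ means that the expression vanishes. Our aim is an identity
\begin{equation}\label{eq:split}
f=p\,Z+q\,e_d+\Dv A,
\end{equation}
valid for all $f$. Here $p$ and $q$ have depth $k$, the skew-symmetric matrix $A$ has depth $k-1$, and $Z$ is a divergence-free field, independent of $f$, whose flow is known in closed form.

The construction rests on one formula. If $\dv X=0$, the definition of $\Dv$ gives
\begin{equation}\label{eq:key}
\partial_l(\psi X)=(\partial_l\psi)\,X+\psi\,\partial_lX=\Dv(\psi\,X\wedge e_l)+(X\psi)\,e_l .
\end{equation}
The middle expression has the form of a tangent vector in a dynamical low-rank approximation: one term changes the coefficient and the other moves the basis. Formula \eqref{eq:key} shows that, modulo a field with a known potential, any multiple of the basis velocity $\partial_lX$ can be exchanged for a field in the plane of $X$ and $e_l$.

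We keep track of intermediate decompositions as follows.

\begin{definition}\label{def:type}
Let $1\leq n\leq d-1$. A \emph{representation of type $(n,r,m)$} is an identity, valid for all $f$,
\begin{equation}\label{eq:rep}
f=\sum_{i=1}^r\phi_iX_i+\sum_{j=n+1}^d\chi_je_j+\Dv A,
\end{equation}
where $\phi_i$ and $\chi_j$ have depth $m$, and $A$ is skew-symmetric of depth $m-1$. The $X_i$ are polynomial fields, independent of $f$, whose $a$-th component vanishes for $a>n$ and depends only on $x_{a+1},\ldots,x_n$ for $a\leq n$.
\end{definition}

Such fields $X_i$ are divergence free. The expansion $f=\sum_i f_ie_i$ is a representation of type $(n,n,0)$ for every $n$. The number $r$ can always be increased by appending zero fields.

\subsection{Rotating basis}

For $r\geq2$ let
\[
\Omega:=\sum_{j=1}^{r-1}e_{j+1}\wedge e_j\in\R^{r\times r},\qquad E(\tau):=\exp(\tau\Omega).
\]
The matrix $E(\tau)$ is orthogonal. From $E'=E\Omega$, its columns satisfy $E_j'=E_{j+1}-E_{j-1}$, where $E_0=E_{r+1}=0$.

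\begin{proposition}\label{prop:rot}
A representation of type $(d-1,r,m)$ with $r\geq2$ yields a splitting \eqref{eq:split} with $k=m+r-1$ and $Z=\sum_iE_{i1}(x_d)X_i$. The flow of $Z$ is polynomial in time.
\end{proposition}
\begin{proof}
Set $Z_j:=\sum_iE_{ij}(x_d)X_i$ and $\psi_j:=\sum_iE_{ij}(x_d)\phi_i$ for $1\leq j\leq r$, and $Z_0:=Z_{r+1}:=0$. The $X_i$ do not depend on $x_d$ and have no $d$-th component. Together with the orthogonality of $E$, this gives
\[
\dv Z_j=0,\qquad \partial_dZ_j=Z_{j+1}-Z_{j-1},\qquad \sum_{i=1}^r\phi_iX_i=\sum_{j=1}^r\psi_jZ_j .
\]
Define functions $b_j$ by the backward recursion
\begin{equation}\label{eq:rec}
b_{r+1}=b_r=0,\qquad b_{j-1}=\psi_j-\partial_db_j+b_{j+1},\qquad j=r,\ldots,1.
\end{equation}
By induction, $b_j$ has depth $m+r-1-j$ for $0\leq j\leq r-1$. Collecting the coefficients of each $Z_j$, we obtain
\[
b_0Z_1+\sum_{j=1}^{r-1}\partial_d(b_jZ_j)=\sum_{j=1}^r\big(b_{j-1}+\partial_db_j-b_{j+1}\big)Z_j=\sum_{j=1}^r\psi_jZ_j .
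\]
We apply \eqref{eq:key} to each term $\partial_d(b_jZ_j)$ and insert the result in \eqref{eq:rep}. This gives \eqref{eq:split} with
\begin{equation}\label{eq:pq}
Z=Z_1,\qquad p=b_0,\qquad q=\chi_d+\sum_{j=1}^{r-1}Z_jb_j,
\end{equation}
and with the potential $A+\sum_{j=1}^{r-1}b_j\,Z_j\wedge e_d$. These expressions have the stated depths.

Finally, $x_d$ is constant along the orbits of $Z$. For fixed $x_d$, the $a$-th component of $Z$ is a polynomial in $x_{a+1},\ldots,x_{d-1}$. The flow is thus obtained by back substitution and is polynomial in time.
\end{proof}

Starting from the representation of type $(d-1,d-1,0)$ we obtain the following.

\begin{corollary}\label{cor:simple}
For $d\geq3$ there is a splitting \eqref{eq:split} with $k=d-2$, in which $Z$ is a unit vector depending only on $x_d$, and $A=a\wedge e_d$ for a vector field $a$ orthogonal to $e_d$.
\end{corollary}

\begin{remark}
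In Corollary~\ref{cor:simple} the moving plane has the orthonormal basis $U=[Z_1\,|\,e_d]$. Its velocity $\partial_dU=[Z_2\,|\,0]$ satisfies $U^\top\partial_dU=0$, as in \cite{P21}. If $f'$ denotes the first $d-1$ components of $f$, the recursion \eqref{eq:rec} solves the equation $\partial_da+pZ=f'$. When $Z$ is constant, the components of $a$ orthogonal to $Z$ can only be found by integration in $x_d$. The rotation of $Z$ is what removes the integrals.
\end{remark}

\subsection{Reduction of the number of derivatives}

The depth $d-2$ arises because a single coordinate drives the basis. If many coordinates are used at once, the number of directions can be reduced from $r$ to about $2\sqrt r$ at the price of one derivative.

\begin{lemma}\label{lem:compress}
Let $\mu,\nu\geq1$ and $n+\mu\leq d-1$. A representation of type $(n,\nu(\mu+1),m)$ yields one of type $(n+\mu,\nu+\mu,m+1)$.
\end{lemma}
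\begin{proof}
Label the fields and their coefficients as $X_{ij}$ and $\phi_{ij}$, with $1\leq i\leq\nu$ and $0\leq j\leq\mu$. Set
\[
W_i:=X_{i0}+\sum_{j=1}^\mu x_{n+j}X_{ij},\qquad \psi_{ij}:=\phi_{ij}-x_{n+j}\phi_{i0}\quad(j\geq1).
\]
The fields $W_1,\ldots,W_\nu,e_{n+1},\ldots,e_{n+\mu}$ have the form required in Definition~\ref{def:type}, with $n+\mu$ in place of $n$. Since $\partial_{n+j}W_i=X_{ij}$,
\[
\sum_{j=0}^\mu\phi_{ij}X_{ij}=\phi_{i0}W_i+\sum_{j=1}^\mu\psi_{ij}\,\partial_{n+j}W_i ,
\]
and by \eqref{eq:key}
\[
\psi_{ij}\,\partial_{n+j}W_i=-(\partial_{n+j}\psi_{ij})\,W_i+(W_i\psi_{ij})\,e_{n+j}+\Dv(\psi_{ij}\,W_i\wedge e_{n+j}).
\]
The new coefficients have depth $m+1$ and the new potential has depth $m$.
\end{proof}

Define integers by $\rho_0:=3$ and
\[
\mu_l:=\lfloor\rho_l/2\rfloor,\qquad \nu_l:=\lceil\rho_l/2\rceil,\qquad \rho_{l+1}:=\nu_l(\mu_l+1),\qquad d_L:=\rho_L+1+\sum_{l<L}\mu_l .
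\]
Let $k(3):=1$. For $d\geq4$ let $k(d):=L+2$, where $L$ is the least integer with $d\leq d_L$. The first values are
\begin{center}
\begin{tabular}{l|cccccccc}
$d$ up to & 3 & 4 & 6 & 10 & 19 & 55 & 496 & 53857\\ \hline
$k(d)$ & 1 & 2 & 3 & 4 & 5 & 6 & 7 & 8
\end{tabular}
\end{center}

\begin{proposition}\label{prop:fast}
For $d\geq3$ there is a splitting \eqref{eq:split} with $k=k(d)$, in which the flow of $Z$ is polynomial in time. Moreover,
\[
k(d)\leq\min\big\{d-2,\ 5+\lceil\log_2\log_2d\rceil\big\}.
\]
\end{proposition}
\begin{proof}
The case $d=3$ is Corollary~\ref{cor:simple}. For $d\geq4$ set $n:=d-1-\sum_{l<L}\mu_l$. Then $n\leq\rho_L$ because $d\leq d_L$. Also $n\geq1$: if $L=0$ then $n=3$, and otherwise $d>d_{L-1}$ gives $n>\rho_{L-1}-\mu_{L-1}$.

Appending zero fields, we start from a representation of type $(n,\rho_L,0)$. We apply Lemma~\ref{lem:compress} with $(\mu,\nu)=(\mu_l,\nu_l)$ for $l=L-1,\ldots,0$. Each application reduces the number of fields from $\rho_{l+1}$ to $\nu_l+\mu_l=\rho_l$, and we arrive at type $(d-1,3,L)$. Proposition~\ref{prop:rot} then gives a splitting with $k=L+2$.

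The bound $k(d)\leq d-2$ holds because $d_0=4$ and the $d_L$ increase strictly. Finally, $\rho_{l+1}/4\geq(\rho_l/4)^2$ and $\rho_3=12$, so that $d_L>\rho_L\geq4\cdot3^{2^{L-3}}$ for $L\geq3$. The right-hand side exceeds $d$ when $L=3+\lceil\log_2\log_2d\rceil$.
\end{proof}

\section{Volume-preserving integrators}\label{sec:method}

The last term of \eqref{eq:split} is a sum of planar fields,
\begin{equation}\label{eq:planar}
\Dv A=\sum_{i<l}g_{il},\qquad g_{il}:=(\partial_lA_{il})\,e_i-(\partial_iA_{il})\,e_l .
\end{equation}
Each $g_{il}$ has the form \eqref{eq:g} with $Z=e_i$. Composing the corresponding elementary steps with the one for $g_0:=pZ+qe_d$ gives Algorithm~\ref{alg}.

\begin{algorithm}
\caption{First order scheme $\Phi_h$}\label{alg}
\begin{algorithmic}[1]
\Require $x$, $h$, and a splitting \eqref{eq:split}; $\varphi^t$ is the flow of $Z$
\For{all pairs $i<l$ for which the expression $A_{il}$ is not zero}
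\State solve $t=-h\,\partial_iA_{il}(x+te_l)$ and set $c=x+te_l$
\State $x\gets c+h\,\partial_lA_{il}(c)\,e_i$
\EndFor
\State solve $t=h\,q(x+te_d)$ and set $c=x+te_d$
\State \Return $\varphi^{hp(c)}(c)$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
For every $d\geq3$ and every $\sigma\geq1$ there is a consistent, volume-preserving scheme on $\R^d$ of order at least $\sigma$ and of depth
\[
k(d)\leq\min\big\{d-2,\ 5+\lceil\log_2\log_2d\rceil\big\}.
\]
Its stages are computed one after the other, each from a single scalar equation. For $\sigma=1$ it has at most $1+d(d-1)/2$ stages. There is also a first order volume-preserving scheme with $d$ stages and depth $d-2$.
\end{theorem}
\begin{proof}
Consider Algorithm~\ref{alg} with the splitting of Proposition~\ref{prop:fast} or of Corollary~\ref{cor:simple}. In the second case only the $d-1$ entries $A_{id}$ occur, which gives $d$ stages.

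The coefficients of $g_0$ and of the $g_{il}$ at a point $c$ are smooth functions of $c$ and $j^kf(c)$. In an elementary step or its adjoint, the two increments, from the initial point to $c$ and from $c$ to the final point, are therefore $h$ times a smooth function of $h$, $c$ and $j^kf(c)$. Summing increments shows that any composition of such steps, with step sizes proportional to $h$, has the form \eqref{eq:scheme}.

By \eqref{eq:split} and \eqref{eq:planar} we have $f=g_0+\sum g_{il}$. Proposition~\ref{prop:step} then shows that $\Phi_h$ is consistent and of order one. Furthermore,
\begin{equation}\label{eq:divs}
\dv g_{il}=0,\qquad \dv g_0=\dv f-\dv\Dv A=\dv f .
\end{equation}
If $\dv f=0$, then by \eqref{eq:det} all elementary steps and their adjoints have determinant one.

The composition $\Phi^*_{h/2}\circ\Phi_{h/2}$ is symmetric and of order two. If $\Theta_h$ is symmetric and of order $2m$, then
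\[
\Theta_{\gamma h}\circ\Theta_{(1-2\gamma)h}\circ\Theta_{\gamma h},\qquad \gamma=\big(2-2^{1/(2m+1)}\big)^{-1},
\]
is symmetric and of order $2m+2$, see \cite{Y90} and \cite[Section II.4]{HLW06}. All these methods are compositions of elementary steps and their adjoints. Hence they preserve volume and have the same depth as $\Phi_h$.
\end{proof}

The identity \eqref{eq:split} does not use $\dv f=0$. The schemes therefore apply to arbitrary fields, and they also have the property studied by McLachlan and Quispel in \cite{MQ00}.

\begin{corollary}
Let $h>0$ be small. If $\dv f\leq0$, then $\Phi_h$ and $\Phi^*_{h/2}\circ\Phi_{h/2}$ have Jacobian determinant at most one. If $\dv f<0$, the determinant is less than one.
\end{corollary}
\begin{proof}
Combine \eqref{eq:det} with \eqref{eq:divs}.
\end{proof}

\begin{remark}
All stage points lie within $O(h)$ of $x$, so no assumption on the shape or topology of the domain of $f$ is needed. In the splitting of Corollary~\ref{cor:simple} the coefficients are bounded together with their derivatives, because $E$ is orthogonal. If $f$ and its derivatives are bounded on $\R^d$, both maps $c\mapsto x$ and $c\mapsto y$ in \eqref{eq:step} are then small Lipschitz perturbations of the identity. In this case $\Phi_h$ is a global diffeomorphism for small $h$.
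\end{remark}

\section{The three-dimensional case}\label{sec:example}

For $d=3$ the rotating basis consists of
\[
u=(\cos x_3,\sin x_3,0)^\top,\qquad v=\partial_3u=(-\sin x_3,\cos x_3,0)^\top .
\]
The recursion \eqref{eq:rec} gives $b_1=v\cdot f$, and \eqref{eq:pq} becomes
\[
p=2\,u\cdot f-v\cdot\partial_3f,\qquad q=f_3+v^\top(Df)\,u,\qquad A_{13}=b_1\cos x_3,\qquad A_{23}=b_1\sin x_3 .
\]
Algorithm~\ref{alg} performs two planar symplectic Euler steps, with stream functions $A_{13}$ and $A_{23}$, followed by
\[
\tau=x_3+h\,q(x_1,x_2,\tau),\qquad c=(x_1,x_2,\tau)^\top,\qquad y=c+h\,p(c)\,u(\tau).
\]
Only $f$ and $Df$ are evaluated. The coefficients are $2\pi$-periodic, so the scheme is also defined on the torus $(\R/2\pi\mathbb{Z})^3$. This includes fields of nonzero mean, which have no periodic vector potential.

As an illustration, take $f=(\lambda_1x_1,\lambda_2x_2,\lambda_3x_3)^\top$, the type of field used in the negative result of \cite{FS95}. Then
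\[
p=2(\lambda_1x_1\cos x_3+\lambda_2x_2\sin x_3),\qquad q=\lambda_3x_3+\tfrac12(\lambda_2-\lambda_1)\sin2x_3,
\]
and the last step has determinant
\[
\frac{1+h\,[\lambda_1+\lambda_2+(\lambda_1-\lambda_2)\cos2\tau]}{1+h\,[-\lambda_3+(\lambda_1-\lambda_2)\cos2\tau]} .
\]
This equals one exactly when $\lambda_1+\lambda_2+\lambda_3=0$. The numerical map is nonlinear although the field is linear, which is why the obstruction of \cite{FS95} does not apply.

\section{Limits of volume-preserving schemes}\label{sec:lower}

\subsection{Splittings along fixed subspaces}

An operator $S$ acting on vector fields is \emph{local} if the restriction of $S(f)$ to any open set depends only on the restriction of $f$ to that set. We assume neither linearity nor finite order.

\begin{proposition}
Let $d\geq2$ and let $V_1,\ldots,V_m$ be proper linear subspaces of $\R^d$. There are no local operators $S_1,\ldots,S_m$ such that, for every divergence-free $f$, each $S_j(f)$ is a smooth divergence-free field with values in $V_j$, and $f=\sum_jS_j(f)$.
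\end{proposition}
\begin{proof}
Suppose that such operators exist. After subtracting $S_j(0)$ from $S_j$, the support of $S_j(f)$ is contained in that of $f$. Choose unit vectors $n_j\perp V_j$, and rotate the coordinates so that $n_j\cdot e_1\neq0$ for all $j$. Let $\ell_j>0$ be the maximum of $n_j\cdot x$ on the unit circle of the $(x_1,x_2)$-plane, attained at the polar angle $\theta_j$.

Let $N$ be the open $\varepsilon$-neighborhood of this circle, with $\varepsilon<\min_j\ell_j$. The polar angle $\theta$ is multivalued on $N$, but $\nabla\theta$ is well defined. Take $f=\chi\,(-x_2,x_1,0,\ldots,0)^\top$, where $\chi\geq0$ is nonzero, independent of $\theta$, and compactly supported in $N$. Then $\dv f=0$ and
\[
\int_N f\cdot\nabla\theta=\int_N\chi>0 .
\]

On the cross-sections of $N$ at the angles $\theta_j$ and $\theta_j+\pi$, the function $n_j\cdot x$ is positive and negative, respectively. Each hyperplane $\Pi=\{n_j\cdot x=t\}$ therefore misses one of them, and $\theta$ has a smooth single-valued branch on $\Pi\cap N$. The field $S_j(f)$ is tangent to $\Pi$, divergence free within $\Pi$, and compactly supported in $\Pi\cap N$. Integration by parts gives $\int_{\Pi\cap N}S_j(f)\cdot\nabla\theta=0$. Integrating in $t$ and summing over $j$, we get $\int_Nf\cdot\nabla\theta=0$, a contradiction.
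\end{proof}

\subsection{Derivative-free schemes}

The next two theorems are proved by changing $f$ near one stage point. To do so we first remove coinciding stage points.

\begin{lemma}\label{lem:distinct}
Suppose that a consistent, volume-preserving scheme of depth $k$ exists. Then there is a finite list of consistent schemes of depth $k$, all explicit if the given one is, with the following property. For every small $h>0$ there are a scheme in the list, a point $|x_0|<1$, and a divergence-free $f_0$ with $\|f_0\|_{C^{k+1}(\R^d)}<1$, such that:
\begin{itemize}
\item[(i)] the stage points at $(x_0,f_0)$ are pairwise distinct;
\item[(ii)] $\det D\Phi_h(x)=1$ for all $x$ near $x_0$ and all divergence-free $f$ near $f_0$ in $C^{k+1}$.
\end{itemize}
\end{lemma}
\begin{proof}
To each partition of the stage indices associate a reduced scheme: keep the first stage of each class, and substitute its data $(c_i,K_i)$ for those of the other members. These schemes form the list. They inherit consistency and explicitness.

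Fix $h$. Among all pairs $(x,f)$ obeying the stated bounds, choose $(x_0,f_0)$ so that the given scheme has the largest number of distinct stage points. Stage points depend continuously on $(x,f)$, so distinct ones remain distinct nearby. By maximality, coinciding ones continue to coincide. Near $(x_0,f_0)$ the stage points thus solve the equations of one reduced scheme. By uniqueness for small $h$, this scheme agrees there with the given one.
\end{proof}

From now on we work with the scheme provided by Lemma~\ref{lem:distinct}. For small $h$ and bounded $(x,K)$, the equations $c_i=x+hG_i(h,x,c,K)$ can be solved for $c$. We may therefore assume that $G_i$ and $H$ depend only on $(h,x,K)$. This does not affect consistency or explicitness.

Let $H_i$ be the derivative of $H$ with respect to the constant term of $K_i$. We differentiate the consistency condition along constant fields and use $K_i=j^kf(x)+O(h)$. This gives
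\begin{equation}\label{eq:cons}
\sum_{i=1}^sH_i=I+O(h).
\end{equation}
The constants in such estimates do not depend on the choices made in Lemma~\ref{lem:distinct}.

We also need a variant of the lemma of Feng and Shang \cite{FS95}.

\begin{lemma}\label{lem:BC}
Let $d\geq3$ and $B,C\in\R^{d\times d}$. If $\det(I+BT)=\det(I+CT)$ for all traceless $T$ near zero, then $B=C$.
\end{lemma}
\begin{proof}
Both sides are polynomials, so the identity holds for all complex traceless $T$. Expanding the logarithms, we get $\tr\big((BT)^m\big)=\tr\big((CT)^m\big)$ for all $m\geq1$. The case $m=1$ gives $B=C+\lambda I$.

Choose a complex basis in which $C$ is triangular, with diagonal entries $\gamma_i$, and take $T=\diag(t)$ in this basis. The case $m=2$ with $t=e_i-e_j$ gives $\lambda(\gamma_i+\gamma_j+\lambda)=0$ for $i\neq j$. If $\lambda\neq0$, it follows from $d\geq3$ that $\gamma_i=-\lambda/2$ for all $i$. The case $m=3$ with $t=(1,1,-2,0,\ldots,0)$ then gives $(\lambda/2)^3=(-\lambda/2)^3$, a contradiction.
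\end{proof}

\begin{theorem}\label{thm:depth0}
For $d\geq3$, no consistent scheme of depth $0$ is volume preserving. In particular, for $d=3$ the least depth of a consistent, volume-preserving scheme is exactly $1$.
\end{theorem}
\begin{proof}
Suppose that such a scheme exists, and apply Lemma~\ref{lem:distinct}. Here $K_i=f(c_i)$. Let $G=(G_1,\ldots,G_s)$, let $\mathbf 1\in\R^{sd\times d}$ be the stack of $s$ identity matrices, and let
\[
J:=\diag\big(Df_0(c_1),\ldots,Df_0(c_s)\big).
\]
Differentiating \eqref{eq:scheme} at $x_0$ gives $\det D\Phi_h(x_0)=\delta(J)$, where
\begin{equation}\label{eq:delta}
\delta(J):=\det\Big(I+hH_x+hH_KJ\,(I-hG_KJ)^{-1}(\mathbf 1+hG_x)\Big).
\end{equation}
The partial derivatives of $G$ and $H$ are evaluated at the stage data of $(x_0,f_0)$ and kept fixed. By the Schur complement formula, $\delta(J)=\det M(J)/\det N(J)$ with
\[
N(J):=I-hG_KJ,\qquad
M(J):=\begin{pmatrix}I-hG_KJ&-(\mathbf 1+hG_x)\\ hH_KJ& I+hH_x\end{pmatrix}.
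\]
Both matrices are invertible, since $h$ is small and $\delta(J)=1$.

Adding a matrix $T\in\R^{d\times d}$ to the $i$-th block of $J$ changes $M$ by a term $\alpha T\beta^\top$, where $\alpha$ and $\beta$ have $d$ columns and do not depend on $T$. Hence $\det M$ is multiplied by $\det(I+B_iT)$, with $B_i=\beta^\top M^{-1}\alpha$. In the same way $\det N$ is multiplied by $\det(I+C_iT)$ for some $C_i\in\R^{d\times d}$.

Let $T$ be small and traceless. By Lemma~\ref{lem:poly}(ii) we can add to $f_0$ a small divergence-free field that equals $T(\cdot-c_i)$ near $c_i$ and vanishes near the other stage points. This leaves $c$ and $K$ unchanged and adds $T$ to the $i$-th block of $J$. Volume preservation gives $\det(I+B_iT)=\det(I+C_iT)$, and so $B_i=C_i$ by Lemma~\ref{lem:BC}.

Thus the derivative of $\delta$ at $J$ with respect to each diagonal block vanishes in all directions, including those with nonzero trace. On the other hand, \eqref{eq:delta} and \eqref{eq:cons} give
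\[
\frac{d}{dt}\,\delta(J+tI)\Big|_{t=0}=h\tr\sum_{i=1}^sH_i+O(h^2)=hd+O(h^2),
\]
which is not zero for small $h>0$. This contradiction proves the first claim. The second follows from it and Theorem~\ref{thm:main}.
\end{proof}

\subsection{Explicit schemes}

\begin{theorem}
For $d\geq2$, no consistent explicit scheme, of any depth, is volume preserving.
\end{theorem}
\begin{proof}
Suppose that such a scheme exists, and apply Lemma~\ref{lem:distinct}. Let $K^0$ be the stage data of $(x_0,f_0)$, and let $\mathcal W$ be a small product of balls around $(x_0,K^0)$ in $\R^d\times(\Pcal_k^0)^s$.

Every $(x,K)\in\mathcal W$ comes from a divergence-free $f$ close to $f_0$. Indeed, the points $c_i=x+hG_i(h,x,K)$ are distinct, and by Lemma~\ref{lem:poly}(ii) we can correct $f_0$ near each $c_i$ by the small polynomial $K_i-j^kf_0(c_i)$.

By \eqref{eq:cons}, the function $Y(x,K):=x+hH(h,x,K)$ depends on $K$ in $\mathcal W$. Let $i$ be the largest index such that $Y$ depends on $K_i$. Let $m$ be the largest degree such that $Y$ depends on the homogeneous part of $K_i$ of that degree. Choose a point of $\mathcal W$ at which the derivative $\Lambda$ of $Y$ with respect to this part is not zero, and let $(x,f)$ be a pair that produces it.

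Let $P$ be a small divergence-free homogeneous polynomial field of degree $m+1$. Add to $f$ a divergence-free field that equals $P(\cdot-c_i)$ near $c_i$ and vanishes near the other stage points. Since the scheme is explicit, $c_1,\ldots,c_i$ and $K_1,\ldots,K_{i-1}$ are unchanged as functions of the initial point near $x$. By the choice of $i$ and $m$, the only effect on the Jacobian at $x$ is to add to it the linear map
\[
w\longmapsto\Lambda\big[(Dc_i\,w)\cdot\nabla P\big].
\]
The matrices $Dc_i$ and $D\Phi_h$ are invertible for small $h$. For $\xi\neq0$ and $a\perp\xi$, set
\[
\zeta(\xi,a):=Dc_i\,(D\Phi_h)^{-1}\Lambda\big[a(\xi\cdot z)^m\big]\in\R^d .
\]
Take a second pair $\eta\neq0$, $b\perp\eta$, and let $(m+1)P=t\,a(\xi\cdot z)^{m+1}+t'\,b(\eta\cdot z)^{m+1}$. Volume preservation gives, for all small $t$ and $t'$,
\[
\det\big(I+t\,\zeta(\xi,a)\,\xi^\top+t'\,\zeta(\eta,b)\,\eta^\top\big)=1 .
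\]
The coefficients of $t$ and $t'$ give $\xi\cdot\zeta(\xi,a)=\eta\cdot\zeta(\eta,b)=0$. The coefficient of $tt'$ then gives
\begin{equation}\label{eq:prod}
\big(\eta\cdot\zeta(\xi,a)\big)\big(\xi\cdot\zeta(\eta,b)\big)=0 .
\end{equation}

Let $\Xi$ be the set of $\xi\neq0$ such that $\zeta(\xi,a)\neq0$ for some $a\perp\xi$. It is open, and it is not empty by Lemma~\ref{lem:poly}(i), because $\Lambda\neq0$. Fix $\xi\in\Xi$ and a corresponding $a$. The first factor in \eqref{eq:prod} is nonzero for a dense set of $\eta$. By continuity, $\xi\cdot\zeta(\eta,b)=0$ for all pairs $(\eta,b)$. Since $\Xi$ spans $\R^d$, we conclude that $\zeta$ vanishes identically, which contradicts $\Xi\neq\emptyset$.
\end{proof}

\section{Concluding remarks and future work}\label{sec:concl}

Exact volume preservation, for all divergence-free fields and to any order of accuracy, can be achieved with a fixed number of stages that evaluate the field and its derivatives near the current state. A moving plane in the splitting takes the place of the antiderivatives required by earlier methods. In three dimensions the resulting schemes have the least possible depth, and in no dimension can they be made explicit.

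Several questions remain open. For $d\geq4$ our results place the least depth between $1$ and $k(d)$, and we do not know whether it is bounded as $d\to\infty$. The schemes depend on a choice of coordinates, and the existence of affine equivariant volume-preserving schemes of finite depth is not decided here. Finally, the results of this paper are theoretical, and we have not tested the schemes numerically. Their error constants involve higher derivatives of $f$, and their dependence on the choice of the moving basis deserves a computational study.

\end{document}
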